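\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{main1}{Main Theorem I}
\newtheorem*{main2}{Main Theorem II}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{de*}{Definition}
\newtheorem*{ex*}{Example}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\kb}{\bar k}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\Tor}{Tor}
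\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Optimal universality of high-strength tensors over finite and local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field, a tensor of high strength specialises to every tensor of its type in a given dimension $m$. We show that over finite fields and non-archimedean local fields, of residue characteristic larger than the degree $d$, strength of order $m^{d-1}$ suffices. This exponent is optimal. It comes from a criterion in the style of Hall's marriage theorem: a linear system of forms has a nonsingular rational zero, and takes every value, as soon as each of its $\rho$-dimensional subsystems contains a form of strength at least $C\rho$. The constant $C$ does not depend on the number of forms.
\end{abstract}

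\maketitle

\section{Introduction}

Fix an integer $d\geq2$ and a prime $p>d$. Let $K$ be a finite field of characteristic $p$ or a non-archimedean local field of residue characteristic $p$. Let $S_\lambda$ be the Schur functor of a partition $\lambda\vdash d$, and let $V$ be a finite-dimensional $K$-vector space. Call $f\in S_\lambda(V)$ \emph{$m$-universal} if every element of $S_\lambda(K^m)$ equals $S_\lambda(\phi)f$ for some $K$-linear map $\phi\colon V\to K^m$.

\begin{ex*}
For $\lambda=(d)$, this says that every form of degree $d$ in $m$ variables over $K$ arises from $f$ by a linear substitution with coefficients in $K$.
\end{ex*}

\begin{de*}[\cite{BDDE}]
The \emph{strength} of $f$ is the least number of terms $\alpha(g,h)$ with sum $f$, where each $\alpha\colon S_\mu(V)\times S_\nu(V)\to S_\lambda(V)$ is bilinear and $\GL(V)$-equivariant and $0<|\mu|,|\nu|<d$. For forms, the terms are products $gh$. In the two main theorems, strength is computed over $\bar K$.
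\end{de*}

\begin{main1}
There is a constant $C=C(d,p)$ such that every $f\in S_\lambda(V)$ of strength at least $Cm^{d-1}$ is $m$-universal.
\end{main1}

No smaller exponent works; see Example~\ref{ex:optimal}. Universality of high-strength forms is due to Kazhdan and Ziegler \cite{KZ}. Bik, Danelon, Draisma and Eggermont \cite{BDDE} proved it for all polynomial functors over algebraically closed fields of characteristic zero, without a bound. The case of non-closed fields motivated the work of Bik, Draisma and Snowden \cite{BDS} on Brauer's theorem. Their density theorem was made effective by Lampert \cite{La}; see also \cite{LSZ}. For $r$ forms, these bounds are of the same quality as Wooley's bound $(rd^2)^{2^{d-1}}$ for $p$-adic solubility \cite{Wo}, and universality involves about $m^d$ forms.

Any criterion that asks for the strength of each member of a system to exceed the number of equations stops at $m^d$. Our second main result only asks each subsystem to be strong compared with its own size.

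\begin{main2}
There is a constant $C=C(d,p)$ with the following property. Let $f_1,\ldots,f_r\in K[x_1,\ldots,x_n]$ be linearly independent forms of degree $d$. Suppose that for every subspace $U'$ of their span, $U'\otimes\bar K$ contains a form of strength at least $C\dim U'$. Then the $f_i$ have a common zero in $K^n$ at which their Jacobian has rank $r$, and $(f_1,\ldots,f_r)\colon K^n\to K^r$ is surjective.
\end{main2}

Here all of the $f_i$ may have bounded strength while $r$ tends to infinity. Their values need not be close to equidistributed. For diagonal forms of degree $p-1$ over $\FF_p$, the theorem gives the additive basis conjecture of Jaeger, Linial, Payan and Tarsi (Example~\ref{ex:additive}), which was proved recently by Yu \cite{Yu} for $p=3$ and in \cite{ABC} for all $p$. Main Theorem II extends that result to arbitrary forms and to local fields.

The proof leads to systems of forms of mixed degrees over the residue field. For these we develop the relative strength of Lampert and Ziegler \cite{LZ} with linear bounds that do not depend on the number of equations of lower degree. For a single multilinear form without side conditions, a linear bound over all finite fields is due to Chen and Ye \cite{CY}.

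Several ideas are borrowed. Passing to generic subsystems and proving exactness in low degrees follows \cite{Yu}. Differentiating relations modulo $p$-th powers is used in \cite{BS}. Descent by convexity goes back to Kempf \cite{Ke} and was applied to tensor ranks by Derksen \cite{De}. Minimal models of $p$-adic systems are classical; see \cite{HB,DW}. Our models also allow nonlinear changes of variables.

\subsection*{Structure of the paper}
In \S\ref{sec:def} we define stable systems and state two theorems about them. The first is proved over $\bar\FF_p$ in \S\ref{sec:geo}. In \S\ref{sec:free} we study stable systems modulo $p$-th powers, and in \S\ref{sec:desc} we use this to prove both theorems over finite fields. The main theorems follow in \S\ref{sec:main}, and \S\ref{sec:ex} contains examples.

\section{Definitions and main results}\label{sec:def}

Until \S\ref{sec:main}, $k$ is a finite field of characteristic $p$ or its algebraic closure $\kb$. Let $R=k[x_1,\ldots,x_n]$, where the variables have degrees in $\{1,\ldots,d\}$. Unless stated otherwise, constants and $O(\cdot)$ depend only on $d$ and $p$.

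\subsection{Stable systems}

A \emph{form} is a homogeneous element of $R$ with a specified degree in $\{1,\ldots,d\}$. A \emph{system} $E$ is a finite-dimensional vector space, graded in these degrees, with a graded linear map to $R$. The map need not be injective, and we identify a list of forms with the system having that basis. Write $|E|=\dim E$. A \emph{subsystem} is a graded subspace.

Zero sets $V(E)$ are taken over $\kb$. They are weighted cones, so one more homogeneous equation lowers their dimension by at most one. The \emph{height} of a system $J$ modulo $E$ is $\dim V(E)-\dim V(E,J)$. If $E$ is a regular sequence, this number does not drop when $E$ is replaced by a subsystem.

\begin{de}
For a form $f$ of degree $j$, let $\str_E(f)$ be the least size of a system $G$ of degree $<j$ with $f\in(E_{<j},G)$. It is infinite if $f$ has a linear term, and at most $n$ otherwise.

We call $E$ \emph{$C$-stable} if $|G|\geq C\dim U$ whenever $G$ has degree $<j$ and a subspace $U\subseteq E_j$ maps into $(E_{<j},G)$. Over $\kb$, we call $E$ \emph{$C$-regular} if
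\[ \dim\{f\in E_j\mid \str_E(f)\leq s\}\leq s/C\qquad\text{for all }j\text{ and all }s\geq0, \]
and \emph{$(C,L)$-regular} if moreover $\str_E(f)\geq L$ for all nonzero forms $f\in E$.
\end{de}

``Sufficiently stable'' means $C$-stable with $C$ large in terms of $d$, $p$ and the constants already fixed. All three properties pass to subsystems and survive adding variables. A $C$-regular system is $C$-stable and $(C,C)$-regular. Taking generic subspaces in each degree, we see that it has a $(C,L)$-regular subsystem of codimension at most $d\lfloor L/C\rfloor$.

Put $\cost_C(E)=\sum_jC^j\dim E_j$.

\begin{lm}\label{lm:reg}
\begin{enumerate}
\item Given forms of degree $\leq e$, a system of least $\cost_C$ whose ideal contains them is $C$-stable and has degree $\leq e$.
\item Let $E$ be $C'$-stable with $C'\geq2dC^d$. Let $T$ be $C$-stable with $E\subseteq(T)$ and $\cost_C(T)\leq\cost_C(E)+c$. Then $(T)$ is generated by a $C$-stable system $E_0\oplus P$ with $E_0\subseteq E$, $|P|\leq2c$ and $\codim E_0\leq d|P|/C'$.
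\end{enumerate}
\end{lm}
\begin{proof}
(1) If $U,G$ violate stability, then replacing $U$ by $G$ lowers the cost.

(2) We may change $T_j$ modulo $(T_{<j})$. So we can arrange $T_j=E_{0,j}\oplus P_j$, where $E_{0,j}$ is a complement to $E_j\cap(T_{<j})$ in $E_j$. This intersection lies in $(E_{<j},P_{<j})$, so its dimension is at most $|P|/C'$. Hence $|P|\leq\cost_C(P)\leq c+dC^d|P|/C'\leq c+|P|/2$.
\end{proof}

To \emph{regularise $(E,G)$ at level $C$} means to apply both parts, with $c=C^d|G|$.

Substitute for each $x_i$ a generic form of degree $\deg x_i$ in $\tau_1,\ldots,\tau_N$, whose coefficients are new variables of degree $\deg x_i$. The $\tau$-coefficients of the members of $E$ form a system $E^{[N]}$. We have $\dim E^{[N]}_j=\beta_j\dim E_j$, where $\beta_j=\binom{N+j-1}{j}$.

\begin{lm}\label{lm:planes}
If $E$ is $\beta_dC$-stable, then $E^{[N]}$ is $C$-stable.
\end{lm}
\begin{proof}
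Since $j<p$, there are linear forms $\ell_1,\ldots,\ell_{\beta_j}$ in $\tau$ whose $j$-th powers form a basis of $k[\tau]_j$. Each specialisation $x_i(\tau)\mapsto\ell_a^{\deg x_i}x_i$ maps $E^{[N]}$ to $E$, and together they embed $E^{[N]}_j$ in $E_j^{\beta_j}$. So one of them keeps at least a fraction $1/\beta_j$ of the dimension of a given subspace.
\end{proof}

\subsection{Birch rank}

Let $f_1,\ldots,f_t$ be a basis of $E$, and let $f$ have degree larger than that of $E$. Put
\[ b_E(f)=n-t-\dim\Big\{(x,\mu)\in V(E)\times\Aff^t\ \Big|\ df(x)=\sum\mu_i\,df_i(x)\Big\}, \]
with $\dim\emptyset=-\infty$. The set is empty if $f$ has a linear term. Otherwise it is a cone, with $\deg\mu_i=\deg f-\deg f_i$. So $b_E(f)\leq h$ is a closed condition on $f$. For a subsystem $E'\subseteq E$ we have
\begin{equation}\label{eq:birch}
b_E(f+g)\leq b_E(f)+2\str_E(g),\qquad b_E(f)\leq b_{E'}(f)\leq b_E(f)+2\codim E'.
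\end{equation}
For the first inequality write $g=\sum\ell_if_i+\sum g_ah_a$, impose $g_a=h_a=0$ and shift $\mu$ by $\ell(x)$. For the other two impose $f_i=0$, respectively $\mu_i=0$, for the omitted indices. In particular $b_E\leq2\str_E$.

Finally, put
\[ \sigma(E)=n-t-\dim\Big\{(x,\mu)\in V(E)\times(\Aff^t\setminus0)\ \Big|\ \sum\mu_i\,df_i(x)=0\Big\}. \]
Call $x\in V(E)$ \emph{critical} for $f$ if the Jacobian of $(E,f)$ at $x$ has rank $\leq t$. Suppose $\dim V(E)=n-t$. Then the critical locus has codimension at least $\min(b_E(f),\sigma(E))$ in $V(E)$, and exactly $b_E(f)$ if $b_E(f)<\sigma(E)$.

\subsection{Two theorems on stable systems}

\begin{thm}\label{thm:structure}
There is a constant $B$ such that the following hold.
\begin{itemize}
\item[(S1)] Let $E$ be $B$-stable of degree $<e$, and let $U\subseteq R_e$ be a subspace with $b_E\leq h$ on $U\otimes\kb$, where $h\geq0$. Then $U\subseteq(E,G)$ with $\deg G<e$ and $|G|\leq Bh$.
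\item[(S2)] For each $C$, every sufficiently stable system is $C$-regular over $\kb$.
\item[(S3)] A $(B,L)$-regular system $E$ is a regular sequence, and $\sigma(E)\geq L/B$.
\item[(S4)] If $E$ is $B$-stable and $J$ has height $\leq h$ modulo $E$, then $J\subseteq(E,G)$ with $\deg G\leq\deg J$ and $|G|\leq Bh$.
\end{itemize}
\end{thm}

In (S3) we may take $L\geq B$. Then $R/(E)$ is a complete intersection that is smooth in codimension one, so it is a normal domain.

\begin{thm}\label{thm:points}
Let $k$ be finite and let $f_1,\ldots,f_t$ be a sufficiently stable system. Then the $f_i$ have a common zero in $k^n$ with Jacobian of rank $t$, and they define a surjection $k^n\to k^t$.
\end{thm}

Together with Lemma~\ref{lm:reg}(1), these theorems give a linear form of regularisation.

\begin{cor}
Any $r$ forms over a finite field $k$ lie in an ideal generated by $O(r)$ forms that define a geometrically integral, normal complete intersection with a smooth $k$-point.
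\end{cor}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:geo}

We use induction on a bound $e\leq d$ for the degrees. In \S\S\ref{ss:lead} and \ref{ss:S1}, $B$ is the constant for the degrees already treated. For $k=\kb$ this section is self-contained. For finite $k$ the same induction also needs Propositions~\ref{prop:desc} and~\ref{prop:S2}, which are proved using the case of $\kb$.

\subsection{Leading forms}\label{ss:lead}

Given a system $P$, let $\pi$ be a list of new variables corresponding to a basis of $P$, with the same degrees. A form $\phi\in R[\pi]$ has \emph{order} $a$ if each of its monomials has exactly $a$ factors from $\pi$. The forms in $(P)^a$ are the $\phi(x,P)$ with $\phi$ of order $a$. We always assume $a\geq1$ and $\deg P<\deg\phi$. Let $\nabla\phi$ be the system of partial derivatives with respect to $\pi$. Put $B_1=(d+1)B$.

The next two lemmas use (S4) only in the degrees of $T$ and $\nabla\phi$.

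\begin{lm}\label{lm:raise}
Let $T$ be a $B$-stable system in $R$. If $\phi$ has order $a$ and $\nabla\phi$ has height $\leq h$ modulo $T$, then $\phi(x,P)\in(T)(P)^a+(G)$ with $\deg G<\deg\phi$ and $|G|\leq B_1h$.
\end{lm}
\begin{proof}
By (S4) and Euler's identity in $\pi$, we have $\phi\in(T,G')$ with $|G'|\leq Bh$. Split the members of $G'$ by order, take the part of order $a$, and substitute $\pi=P$.
\end{proof}

\begin{lm}\label{lm:NF}
For each $\epsilon\in(0,1)$ there is a $c>0$ such that for each $C$ there is an $N_1$ with the following property. Let $E$ be sufficiently stable, and let $f$ have degree $j$ and $0<s=\str_E(f)<\infty$. Then there are a $C$-stable system $T=E_0\oplus P$ with $E_0\subseteq E$, a system $G$, a form $\phi$ of some order, and a number $m\in[cs,s]$ such that:
\begin{enumerate}
\item $P$ and $G$ have degree $<j$, $|P|\leq N_1s$, and $|G|+\codim E_0\leq\epsilon m$;
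\item $f\in\phi(x,P)+(E_{0,<j},G)$;
\item $\nabla\phi$ has height $\geq m$ modulo $T$.
\end{enumerate}
\end{lm}
\begin{proof}
Regularise $E$ together with $s$ forms that witness $\str_E(f)$, at level $\max(B,C)$, and discard $P_{\geq j}$. Then $f\in(E_{0,<j},P)$ and $|P|\leq N_1s$. If $E$ is stable enough, $\codim E_0$ is as small a multiple of $s$ as we like.

Put $m_a=(1+B_1/\epsilon)^{a-d-1}s$. Conditions (1) and (2) hold with order $1$, $G=0$ and $m=m_1$. Suppose they hold with order $a$ and $m=m_a$, but (3) fails. By Lemma~\ref{lm:raise} they then hold with order $a+1$ and $m=m_{a+1}$. Order $d+1$ is never reached, since it would give $\phi=0$ and $s\leq\epsilon s$.
\end{proof}

\begin{lm}\label{lm:NC}
Fix $M\geq1$. Let $T=E\oplus P_1\oplus\cdots\oplus P_M$ have degree $<e$, with a sufficiently stable subsystem $T_0$ of codimension $\leq h/(M+1)$. Let $\phi_i(x,\pi_i)$ have degree $e$ and order $a_i$, where $\pi_i$ corresponds to $P_i$, and let
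\[ u_i\in\phi_i(x,P_i)+(E,P_1,\ldots,P_{i-1}) \]
be forms of degree $e$. If $b_E\leq h$ on the $\kb$-span of the $u_i$, then $(\nabla\phi_1,\ldots,\nabla\phi_M)$ has height $\leq14h$ modulo $T_0$.
\end{lm}
\begin{proof}
Work over $\kb$. By (S2), $T_0$ has a $(B,B(9h+1))$-regular subsystem of codimension $\leq h/(M+1)$. Intersect it with each summand of $T$ to get $T'=E'\oplus P_1'\oplus\cdots\oplus P_M'$. This omits a system $D$ of at most $2h$ forms. By (S3), $\sigma(E')$ and $\sigma(T')$ exceed $9h$.

Let $\phi'_i$ be $\phi_i$ with the omitted variables set to zero. Modulo $(E',D)$ we have $u_i\equiv\tilde u_i(x,P')$, where $\tilde u_i\in\phi_i'+(\pi_1',\ldots,\pi'_{i-1})$. By \eqref{eq:birch}, $b_{E'}\leq h+4|D|\leq9h$ on the span of the $\tilde u_i(x,P')$.

Put $w_i=(d+1)^{M-i}$. For $t\in\Aff^1$ consider the cone $\{E'=0,\ P'_i=t^{w_i}\pi'_i\}$ and on it the function
\[ F_t=\sum_it^{-a_iw_i}\,\tilde u_i(x,t^{w_1}\pi'_1,\ldots,t^{w_M}\pi'_M). \]
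This is polynomial in $t$, and $F_0=\sum\phi'_i$. For $t\neq0$ the cone is isomorphic to $V(E')$, and the critical locus has dimension $\geq n-|E'|-9h$. By semicontinuity the same holds for $t=0$. There the cone is $V(T')$ times an affine space, and its singular locus has smaller dimension than this. At smooth critical points all $\nabla\phi_i'$ vanish. Now impose $D=0$ and the omitted partial derivatives. This gives $\dim V(T,\nabla\phi_1,\ldots,\nabla\phi_M)\geq n-|E|-13h$. The zero set of $T_0$ in the same space has dimension at most $n-|E|+h$.
\end{proof}

\subsection{Proof of (S1)}\label{ss:S1}

First take a single form $f$ of degree $e$ with $b_E(f)\leq h$ and $\str_E(f)>0$. Apply Lemma~\ref{lm:NF} with $\epsilon=1/56$. By \eqref{eq:birch}, $b_{E_0}(\phi(x,P))\leq h+2\epsilon m$. Lemma~\ref{lm:NC} with $M=1$ gives $m\leq14h+m/2$. Thus for sufficiently stable $E$,
\begin{equation}\label{eq:single}
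b_E(f)\leq h\quad\Longrightarrow\quad\str_E(f)=O(h).
\end{equation}

\begin{lm}\label{lm:halve}
Fix $\delta>0$. If $E$ is sufficiently stable and $b_E\leq h$ on $U\otimes\kb$, then there is a system $Q$ of degree $<e$ with $|Q|=O_\delta(h)$ and $\str_{E\oplus Q}\leq\delta h$ on $U$.
\end{lm}
\begin{proof}
All systems in this proof have degree $<e$. Put $\theta=1+14(e+2)B_1^2$, choose $M\geq\theta^{e+1}/\delta$, and set $\tau_a=\theta^ah/M$. A \emph{chain} of length $l$ consists of forms $f_i\in U$, systems $P_i$ and integers $1\leq a_i\leq e$, for $i\leq l$, such that
\[ f_i\in(E,P_1,\ldots,P_{i-1})+(P_i)^{a_i}+(G_i)\quad\text{with }|G_i|\leq\tau_{a_i}. \]
It is \emph{$C$-good} if $E\oplus P_1\oplus\cdots\oplus P_l$ has a $C$-stable subsystem $T_0$ of codimension $\leq lh/(M(M+1))$. A system $Q$ \emph{raises} the index $i$ if
\[ f_i\in(E,P_1,\ldots,P_{i-1})+(P_i,\ldots,P_l,Q)^{a_i+1}+(G)\quad\text{with }|G|\leq\tau_{a_i+1}. \]
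We prove the following by descending induction on $l\leq M$. The case $l=0$ is the lemma.

\smallskip
\emph{There is a $C_l$ such that for each $C_l$-good chain of length $l$ there is a $Q$ of size $O_\delta(h)$ which either raises an index, or is such that all members of $U$ have strength $\leq\delta h$ modulo $(E,P_1,\ldots,P_l,Q)$.}
\smallskip

Let $l=M$. Some value $a$ equals $a_i$ for all $i$ in a set $I$ with $|I|\geq M/e$. For $i\in I$, subtract the term in $(G_i)$ from $f_i$ to get $u_i$ and $\phi_i$ as in Lemma~\ref{lm:NC}. For the other $i$ take $u_i=\phi_i=0$. Then $b_E\leq h':=h+2|I|\tau_a$ on their span. By that lemma and (S4), all $\nabla\phi_i$ lie in an ideal $(T_0,G_0,G_+)$. Here $G_0\subseteq R$, the members of $G_+$ have positive order, and $|G_0|+|G_+|\leq14B_1h'$.

Regularise $(T_0,G_0)$ at a large fixed level. We get $T'\subseteq(T_0,Q)$ with $|Q|=O_\delta(h)$. Over each $x\in V(T')$, the product of the cones $V(\nabla\phi_i(x,\cdot))$ contains $V(G_+(x,\cdot))$, so their codimensions add up to at most $|G_+|$. Taking $x$ generic, we find an $i\in I$ for which $\nabla\phi_i$ has height at most $|G_+|/|I|\leq14(e+2)B_1\tau_a$ modulo $T'$. By Lemma~\ref{lm:raise} and the choice of $\theta$, the system $Q$ raises $i$.

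Let $l<M$. We may assume that some $f\in U$ has strength $>\delta h$ modulo $(E,P_1,\ldots,P_l)$. Suppose that
\[ f\in(E,P_1,\ldots,P_l)+(Q_a)^a+(G),\qquad|Q_a|=O_\delta(h),\quad|G|\leq\tau_a. \]
For $a=1$ this holds by \eqref{eq:single}. It forces $a\leq e$, because $\tau_{e+1}\leq\delta h$. Regularise $(T_0,Q_a)$ at level $C_{l+1}$, and call the new forms $P_{l+1}$. If $C_l$ is large, then $(f,P_{l+1},a)$ extends the chain to a $C_{l+1}$-good one. Let $Q$ be given by the induction hypothesis. If $Q$ raises $l+1$, repeat with $Q_{a+1}=P_{l+1}\oplus Q$. Otherwise $P_{l+1}\oplus Q$ is as required. There are at most $e$ rounds, and the size bounds do not depend on $C_l$.
\end{proof}

Fix a small $\delta$ and then a large $C$. Starting from $T^{(0)}=E$, we construct $C$-stable systems $T^{(i)}$ with $b_{T^{(i)}}\leq h/2^i$ on $U\otimes\kb$. Given $T^{(i)}$, take $Q$ from Lemma~\ref{lm:halve}, and let $T^{(i+1)}$ have least $\cost_C$ among systems whose ideal contains $(T^{(i)},Q)$. The members of $U$ have strength $\leq\delta h/2^i$ modulo $T^{(i+1)}$. Hence those of $U\otimes\kb$ have strength $O(\delta h/2^i)$; for finite $k$ this is Proposition~\ref{prop:desc}(1). So $b$ is halved if $\delta$ is small.

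Once $h/2^i<1$, we get $U\subseteq(T^{(i)})$ from \eqref{eq:single}. The cost has grown by $O(h)$ in total, so Lemma~\ref{lm:reg}(2) proves (S1).

We record a consequence. Let $\Lambda$ be an irreducible component of the closure of $\{f\in W\mid\str_E(f)\leq s\}$, where $W\subseteq R_e\otimes\kb$ is a subspace. The closed cone $\{b_E\leq4s\}$ contains $\Lambda-\Lambda$, and hence the tangent space at a smooth point of $\Lambda$. By (S1) over $\kb$,
\begin{equation}\label{eq:tangent}
\text{some subspace of $W$ of dimension $\dim\Lambda$ lies in $(E,G)$, where $\deg G<e$ and $|G|=O(s)$.}
\end{equation}
This proves (S2) over $\kb$. For finite $k$, combine it with Proposition~\ref{prop:S2}.

\subsection{Proof of (S3)}

We use the following case of a theorem of Katz \cite[Theorem 4]{Ka}. Let $X$ be a complete intersection cone of dimension $n_0$ over $\FF_q$, and let $\psi$ be a nontrivial additive character. Let $F$ be a polynomial of degree prime to $p$ whose leading form has critical locus of codimension $\geq c\geq2$ in $X$. Then
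\begin{equation}\label{eq:katz}
\Big|\sum_{x\in X(\FF_q)}\psi(F(x))\Big|\ll q^{n_0-(c-1)/2}.
\end{equation}
The implied constant depends only on the number of variables and the degrees. The theorem concerns variables of degree one. To get \eqref{eq:katz} in our grading, substitute $x_i=\sum_{a=1}^Nu_{ia}^{\deg x_i}$ with $N$ huge. This map is flat, it is smooth outside codimension $N$, and each fibre has $q^{(N-1)n}(1+O_{n,N}(q^{1-N/2}))$ points.

We show by induction on $e$ that for $C$ large, each $(C,L)$-regular system $E$ of degree $\leq e$ satisfies
\begin{equation}\label{eq:count}
\#V(E)(\FF_q)=q^{n-|E|}\big(1+O_E(q^{-cL})\big).
\end{equation}
Here $c>0$ is a constant and $q$ runs over the powers of a suitable $q_0$. By orthogonality, the count is $q^{-|E_e|}\sum_{f\in E_e(\FF_q)}S(f)$, where $S(f)$ is the sum of $\psi(f)$ over $V(E_{<e})(\FF_q)$. The term $f=0$ is known by induction, and $S(f)=0$ if $f$ has a linear term.

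For $\max(C,L)\leq s\leq n$ there are $O_E(q^{s/C})$ forms $f$ of strength $s$ over $\kb$. Choose a $(C,s)$-regular subsystem $E'\subseteq E_{<e}$ of codimension $\leq ds/C$. By \eqref{eq:birch}, \eqref{eq:single} and (S3) in lower degree, the critical locus of $f$ on $V(E')$ has codimension $\geq c's$. Now $S(f)$ is the average over $g\in E_{<e}(\FF_q)$ of the sums of $\psi(f+g)$ over $V(E')(\FF_q)$. By \eqref{eq:katz}, these $f$ contribute a relative error $\ll q^{(d+1)s/C-(c's-1)/2}\leq q^{-c's/4}$. This proves \eqref{eq:count}. By Lang--Weil, $E$ is a regular sequence.

Let $\mathrm TE$ be the system of all $f(x)+\partial_vg(x)$ with $f,g\in E$, where $v$ is a second set of variables. The substitutions $v=0$ and $v_i=(\deg x_i)x_i$ map $\mathrm TE$ to $E$ and are jointly injective on it. So $\mathrm TE$ is $(C/2,L)$-regular. The number of pairs $(x,\mu)$ over $\FF_q$ with $x\in V(E)$ and $\sum\mu_i\,df_i(x)=0$ equals $q^{|E|-n}\#V(\mathrm TE)(\FF_q)$. Subtract the pairs with $\mu=0$ and use \eqref{eq:count} for both $E$ and $\mathrm TE$. This gives $\sigma(E)\geq cL$.

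\subsection{Proof of (S4)}\label{ss:S4}

Assume that $E$ is sufficiently stable \emph{over $\kb$}; by (S2) this is enough. We may treat each degree of $J$ separately, so let $J\subseteq R_j$ with $J\cap(E)=0$. Since $(E)$ is geometrically prime, we may assume that $h$ is a positive integer. We may also assume $\dim J>2h$.

Take a subspace $J'\subseteq J\otimes\kb$ of dimension $2h+1$, and regularise $(E,J')$ over $\kb$. We get a regular sequence $T=E_0\oplus P$ with $|P|=O(h)$ and $\codim E_0\leq h$. If $J'$ met $E_j+(T_{<j})$ trivially, we could arrange $J'\subseteq P$. Cutting $V(E,J)$ with the rest of $P$ would then give $|E_0|+|P|\leq|E|+h+|P|-(2h+1)$, which is false.

Hence the forms in $(E_j\oplus J)\otimes\kb$ of strength $O(h)$ project to a cone in $J\otimes\kb$ that meets every such $J'$ nontrivially. So they form a set of dimension $\geq\dim J-2h$. By \eqref{eq:tangent} there is a subspace $U'$ of at least this dimension that consists of forms of strength $O(h)$.

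By (S1) and stability, any subspace of forms of strength $O(h)$ meets $E_j\otimes\kb$ in dimension $\leq h$. If $k$ is finite, this gives $\dim(U'+\gamma U')\leq\dim U'+3h$ for each Galois conjugate $\gamma U'$. By Proposition~\ref{prop:desc}(2) we may then replace $U'$ by a subspace defined over $k$, of dimension $\geq\dim J-O(h)$. In all cases $E_j+U'$ has codimension $O(h)$ in $E_j\oplus J$. Apply (S1) to $U'$ and add a basis of a complement. \qed

\section{Freeness modulo $p$-th powers}\label{sec:free}

In this section $k=\kb$. Put $A=R/(x_1^p,\ldots,x_n^p)$. For a system $T$ with basis $z_1,\ldots,z_t$, the ring $A$ is a module over $H(T)=k[Z_1,\ldots,Z_t]/(Z_i^p)$, with $Z_i$ acting as $z_i$. Put $M(T)=A/(T)$ and $\Omega_T=\prod z_i^{p-1}$. A graded module is \emph{free in degrees $\leq L$} if its $\Tor_1$ with $k$ vanishes in these degrees. It then agrees with a free module in these degrees, and the higher $\Tor$ groups vanish there too. Our aim is to prove $\Omega_T\neq0$ for stable $T$.

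\subsection{Forms with many independent derivatives}

\begin{lm}\label{lm:ann}
Let $T$ be a regular sequence with $A$ free over $H(T)$ in degrees $\leq D+2d$. If a system $J$ kills a nonzero element of $M(T)$ of degree $D$, then $J$ has height $\leq D$ modulo $T$. Here the variables and $T$ may have any positive degrees.
\end{lm}
\begin{proof}
Let $S=R/(T)$ and $S'=k[x_1^p,\ldots,x_n^p]/(z_1^p,\ldots,z_t^p)$. The ring $R/(z_1^p,\ldots,z_t^p)$ is flat over both $S'$ and $H(T)$. So $\Tor^{S'}_i(S,k)=\Tor^{H(T)}_i(k,A)$. The entries of a minimal resolution over $S'$ have degree $\geq p$. Hence for $i\geq1$ this group vanishes in degrees $\leq D+2d+(i-1)p$.

Let $m\geq1$ be the height. The Koszul cochain complex $0\to\cK^0\to\cdots\to\cK^m$ of $J$ on $S$ is exact, and $\cK^i$ is generated in degrees $\geq-id$. Split it into sequences $0\to Q^{i-1}\to\cK^i\to Q^i\to0$ with $Q^0=S$. The given element shows that $\Tor_1^{S'}(Q^1,k)_D\neq0$. As $\Tor_i^{S'}(\cK^{i+1},k)_D=0$ for $i\geq1$, we get $\Tor_m^{S'}(Q^m,k)_D\neq0$. Therefore $D\geq mp-md\geq m$.
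\end{proof}

The next lemma is a homological form of Weyl differencing.

\begin{lm}\label{lm:weyl}
There is a constant $c_1\in(0,1)$ with the following property. Let $T$ be a regular sequence in $R$ with $A$ free over $H(T)$ in degrees $\leq m$. Suppose that $\nabla\phi$ has height $\geq m$ modulo $T$. Then $M=M(T)[\pi]/(\pi^p)$ is free over $H(\phi)$ in degrees $\leq c_1m$.
\end{lm}
\begin{proof}
Suppose that freeness fails in degree $\gamma\geq1$. We show that $m=O(\gamma)$. So we may assume that all degrees below, which are $O(\gamma)$, are smaller than $m$.

The operator $\phi$ has a Jordan block of size $<p$ generated in degree $\leq\gamma$. This size is invertible in $k$, so the tensor product of the block with its dual has a trivial summand. Hence $M\otimes M$, with the operator $F=1\otimes\phi-\phi\otimes1$, has a direct summand $k(-\delta)$ with $\delta=O(\gamma)$.

Use $(x+v,\pi+h)$ as coordinates on the second factor. Tensoring $M[v,h]/(v^p,h^p)$ with the minimal resolution of $k$ over $H(T)$, acting through $T(x+v)$, gives a complex $\cC$. It resolves $M\otimes M$ in degrees $\leq m$. Filter $\cC$ by the order in $v$ plus the homological degree. This is a filtration by subcomplexes, because $T(x+v)\in(v)$. Let $\bar\cC$ be the quotient by the part of filtration $>\delta$. It has length $\leq\delta$ and agrees with $\cC$ in degrees $\leq\delta$. So the projection $\cC\to k(-\delta)$ factors through $\bar\cC$. It follows that $\Tor_i^{H(F)}(k,\bar\cC)$ is nonzero in some degree $O(\gamma)$, for the even number $i\in\{\delta+1,\delta+2\}$.

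The terms of $\bar\cC$ are filtered by nonnegative shifts of $N=M[h]/(h^p)$, on which $F$ acts as $\phi(x,\pi+h)-\phi(x,\pi)$. As $i$ exceeds the length of $\bar\cC$, this operator fails to be free on $N$ in some degree $O(\gamma)$. Filtering by the order in $h$, we see that the same holds for its leading part $F_1=\sum_lh_l\,\partial\phi/\partial\pi_l$.

Now add $2d$ to the degree of each $h_l$. Let $\delta_1=O(\gamma)$ be the first degree in which $F_1$ is not free on $N$. Then $F_1^a\omega=0$ in degree $\delta_1$, for some $0<a<p$ and $\omega\notin F_1N$. Differentiating with respect to $h_l$ gives $F_1^{a-1}\omega\,\partial\phi/\partial\pi_l\in F_1^aN$. This holds in a smaller degree, so $\nabla\phi$ kills $\omega$ in $N/F_1N$. The sequence $(T,F_1)$ is regular, its truncated ring is free over $H(T\oplus F_1)$ in degrees $<\delta_1$, and $\deg\omega+2d<\delta_1$. Lemma~\ref{lm:ann} gives $m-1\leq\deg\omega=O(\gamma)$.
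\end{proof}

\subsection{Cohomology operators}

Let $e_i=\deg z_i$. The complex
\[ X(T)=A\otimes{\textstyle\bigwedge}(\xi_1,\ldots,\xi_t)\otimes k[\chi_1,\ldots,\chi_t],\qquad \partial=\sum_i\Big(z_i\xi_i+\chi_iz_i^{p-1}\frac{\partial}{\partial\xi_i}\Big), \]
computes $\Ext_{H(T)}(k,A)$, and the $\chi_i$ are the operators of \cite{Ei}. Here $\xi_i$ and $\chi_i$ have cohomological degrees $1$ and $2$ and internal degrees $-e_i$ and $-pe_i$. We lower all internal degrees by $\deg\Omega_T$. Put
\[ \nu_j=\text{internal degree}+\tfrac{pj}{2}\cdot\text{cohomological degree}, \]
and let $\low_j$ of a complex be the infimum of $\nu_j$ on its cohomology.

Replacing $z_2$ by $z_2'=z_2+\ell z_1$, with $\ell$ homogeneous, gives an isomorphic complex after the substitution $\chi_1\mapsto\chi_1+\ell^p\chi_2$. Indeed, $g=(z_2'^{\,p-1}-z_2^{p-1})/z_1$ satisfies $z_2g+\ell z_2'^{\,p-1}=\ell^pz_1^{p-1}$. So it suffices to change the $\xi_i$ linearly and conjugate by $1\pm\chi_2g\,\partial_{\xi_1}\partial_{\xi_2}$. In particular, a point $\lambda$ with coordinates $\chi_i$, $e_i=j$, corresponds to the form $\sum\lambda_i^{1/p}z_i\in T_j$.

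Let $X_j(T)$ be the local cohomology complex of $X(T)$ with respect to the $\chi_i$ with $e_i\geq j$. Concretely, each such $k[\chi_i]$ is replaced by $k[\chi_i^{\pm1}]/k[\chi_i]$, placed one cohomological degree higher. This replaces $\Ext$ by $\Tor$ in the variable $z_i$ and undoes its shift. Thus $X_1(T)$ computes $\Tor^{H(T)}(k,A)$, and $X_{d+1}(T)=X(T)$.

\begin{de}
Let $Y_j$ be the cone of $X_j(T)\to X_{j+1}(T)$. We call $T$ \emph{$L$-free} if $\low_jY_j>L$ for all $j$.

For a form $f$ of degree $j$, take $X(T\oplus f)$, make the above replacement for all $z_i\in T$ with $e_i\geq j$, and invert $\chi_f$. Let $a_T(f)$ be $\low_j$ of the result.
\end{de}

On the last complex $\nu_j$ is bounded below, since all powers of the $\chi_i$ that occur have $\nu_j\geq0$.

\begin{lm}\label{lm:lip}
The number $a_T(f)$ depends only on $f$ modulo $(T_{<j})$. For any system $D$,
\[ a_T(f)\geq a_{T\oplus D}(f)\geq a_T(f)-pd\,|D|. \]
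If $f$ has a linear term, then $a_T(f)=\infty$.
\end{lm}
\begin{proof}
The first claim holds because $\ell^p=0$ in $A$ when $\deg\ell>0$. Let $D$ be one form $z$, and let $N$ be the complex defining $a_T(f)$. If $\deg z\geq j$, the new complex is $k\otimes^{\mathbf L}_{H(z)}N$. Otherwise it is $\mathbf R\!\Hom_{H(z)}(k,N)$, lowered by $(p-1)\deg z$. It is filtered by shifts of $N$ that lower $\nu_j$ by at most $pd$. The filtration is increasing and exhaustive in the first case, and finite in each $\nu_j$-degree in the second. Conversely, the composition series of $H(z)$ expresses $N$ as an iterated extension of $p$ nonnegative shifts of the new complex. Finally, a form with a linear term acts freely on $A$, so $a_0(f)=\infty$.
\end{proof}

\begin{lm}\label{lm:Lfree}
Let $T$ be $L$-free. Then $A$ is free over $H(T)$ in degrees $\leq L$, and multiplication by $\Omega_T$ maps $M(T)_{\leq L}$ injectively to $A$. If moreover $M(T)$ is free over $H(f)$ in degrees $\leq L$, then $a_T(f)\geq L-2pd$.
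\end{lm}
\begin{proof}
The cohomology of $X_1$ lies in nonpositive cohomological degrees, and that of $X_{d+1}$ in nonnegative ones. So for $i>0$, the group $H^i(X_{j+1})$ is built from subquotients of the $H^i(Y_l)$ with $l\leq j$. For $i<0$ it is built from those of the $H^{i-1}(Y_l)$ with $l>j$. In both cases it has $\nu_j>L$. Also $M(T)=H^0(X_1)\to H^0(X_{j+1})$ is bijective in internal degrees $\leq L$. The case $j=0$ gives the first claim. For $j=d$ this map is multiplication by $\pm\Omega_T$, which gives the second.

Let $j=\deg f$, and tensor $X_{j+1}(T)$ with the doubly infinite complex whose maps are alternately $f$ and $f^{p-1}$. In each $\nu_j$-degree, $X_{j+1}(T)$ is cohomologically bounded below. So the spectral sequence starting from its cohomology converges, and the result has $\low_j\geq L-2pd$. The complex defining $a_T(f)$ is obtained from this one by taking local cohomology in the $\chi_i$ with $e_i=j$. These have $\nu_j=0$, so the \v Cech complex shows that $\low_j$ does not drop.
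\end{proof}

\begin{lm}\label{lm:perverse}
Let $T$ be $(C,L)$-regular with $L>0$ and $C\geq pd/c$. Suppose that $a_T(f)\geq c\str_T(f)$ for all nonzero forms $f\in T$. Then $T$ is $(cL/3)$-free.
\end{lm}
\begin{proof}
Fix $j$ and let $\Lambda=k[\chi_i:e_i=j]$. When graded by $\nu_j$ alone, $X=X_{j+1}(T)$ is a bounded-below complex of finitely generated free $\Lambda$-modules, whose differential has degree $pj/2$. The complex $Y_j$ computes its hypercohomology on the complement of the origin. A minimal injective resolution shows that $\low_jY_j$ is at least the minimum of $\low_j\mathbf R\Gamma_\fp X_\fp$ over the primes $\fp$ other than the origin. As $\Lambda$ is regular,
\[ \low_j\mathbf R\Gamma_\fp X_\fp=\low_j(X\otimes k(\fp))+\tfrac{pj}{2}\operatorname{ht}\fp. \]
Let $r=\dim V(\fp)$. By semicontinuity, this is at least $\low_j\mathbf R\Gamma_\lambda X-pjr/2$ for each closed point $\lambda\in V(\fp)$.

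By regularity we can choose $\lambda\neq0$ so that its form $f$ has strength $s\geq\max(L,Cr)$. Write $T=T'\oplus f$. Then $\mathbf R\Gamma_\lambda X$ is obtained from the complex defining $a_{T'}(f)$ by taking local cohomology at a nonzero value of $\chi_f$. So its $\low_j$ is at least $a_{T'}(f)\geq a_T(f)\geq cs$. Finally, $cs-pdr/2\geq cs/2\geq cL/2$.
\end{proof}

\subsection{Freeness of regular systems}

\begin{lm}\label{lm:NF2}
In Lemma~\ref{lm:NF} over $\kb$, we may also require that $T$ is $(C,N_0m)$-regular and that $\str_E\geq N_2s$ on the nonzero forms of $E_0$. Here $N_0$ is given together with $C$, and $N_2$ may be chosen after $N_1$.
\end{lm}
\begin{proof}
Apply that lemma with $\epsilon/8$ and a much larger $C$. By (S2), $T$ has a $(C,N_0m)$-regular subsystem, and $E$ has a subsystem with $\str_E\geq N_2s$ on its nonzero forms, each of codimension $\leq\epsilon m/20$. Intersect $P$ with the first and $E_0$ with both. This omits $r\leq3\epsilon m/20$ forms. Add those of degree $<j$ to $G$, and set the omitted variables in $\phi$ to zero. As at the end of the proof of Lemma~\ref{lm:NC}, the height drops by at most $2r$. Replace $m$ by $m/2$.
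\end{proof}

\begin{thm}\label{thm:free}
There is a constant $c>0$ such that for $C$ large, every $(C,L)$-regular system is $cL$-free.
\end{thm}
\begin{proof}
Put $\epsilon=c_1/(2pd)$, and take $E,f,s,T,m$ as in Lemma~\ref{lm:NF2}. We first show:
\begin{equation}\label{eq:gain}
\text{if $T$ and $E_0$ are $m$-free, then }a_E(f)\geq c_1m/2-2pd.
\end{equation}
In degrees $\leq m$, the $P$-adic associated graded of $M(E_0)$ is $M(T)[\pi]/(\pi^p)$, and $u=\phi(x,P)$ induces $\phi$ on it. By Lemma~\ref{lm:weyl}, $M(E_0)$ is free over $H(u)$ in degrees $\leq c_1m$. So $a_{E_0}(u)\geq c_1m-2pd$. By Lemma~\ref{lm:lip},
\[ a_{E_0}(f)\geq a_{E_0\oplus G}(f)=a_{E_0\oplus G}(u)\geq a_{E_0}(u)-pd\,|G|, \]
and passing to $E$ loses at most $pd\codim E_0$ more. This proves \eqref{eq:gain}. Its right side is at least $c_*s$ when $s\geq S_0$, where $c_*>0$ and $S_0\geq1$ depend only on $d$ and $p$.

Call $E$ \emph{$(S,c)$-sound in degree $i$} if $a_E(g)\geq c\str_E(g)$ for all $g\in R_i$ with $\str_E(g)\geq S$. Put $\gamma_j=2^{j-d}c_*$. We prove the following by induction on $j$.

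\smallskip
\emph{There is a $C_j$ as follows. Let $E$ be $C_j$-stable. Suppose that for each $i>j$ there is an $S_i$ such that $E$ is $(S_i,\gamma_j)$-sound in degree $i$ and $\str_E\geq4^jS_i$ on $E_i\setminus0$. Then $E$ is $(S_0,c_*)$-sound in all degrees $\leq j$.}
\smallskip

The case $j=0$ is empty. For $j=d$ the hypothesis on the $S_i$ is empty, and then Lemma~\ref{lm:perverse} gives the theorem.

Let $f$ have degree $\leq j$ and strength $s\geq S_0$. We use descending induction on $s$, the case $s=\infty$ being known. So we may take $E$ to be $(S_j,\gamma_j)$-sound in degree $j$, with $S_j=2s$. Apply Lemma~\ref{lm:NF2} with $C=\max(C_{j-1},S_0,pd/\gamma_0)$ and $N_0=3/\gamma_0$. Each $T'\in\{T,E_0\}$ differs from $E$ by at most $\Delta=(N_1+1)s$ forms. Hence
\[ |\str_{T'}(g)-\str_E(g)|\leq\Delta,\qquad a_{T'}(g)\geq a_E(g)-pd\Delta \]
for all forms $g$ of finite strength. So for $i\geq j$, the system $T'$ is $(S_i',\gamma_{j-1})$-sound in degree $i$, where
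\[ S'_i=2\max\big(S_i,(1+pd/\gamma_0)\Delta\big). \]
Since $\deg P<j$, we have $T'_i=E_{0,i}$. Its nonzero members have $\str_E\geq N_2s$, and also $\str_E\geq4^jS_i$ if $i>j$. If $N_2$ is large in terms of $N_1$, they therefore have $\str_{T'}\geq4^{j-1}S'_i$.

Thus the statement for $j-1$ applies to $T'$. We conclude that $a_{T'}(g)\geq\gamma_0\str_{T'}(g)$ for all nonzero forms $g\in T'$, of every degree. By Lemma~\ref{lm:perverse}, $T$ and $E_0$ are $m$-free. Now \eqref{eq:gain} gives $a_E(f)\geq c_*s$.
\end{proof}

\section{Descent to finite fields}\label{sec:desc}

Let $k$ be finite. The real filtrations of a space $W\otimes\kb$ form a complete CAT(0) space. Any two of them are split by a common basis. In that basis, distance is the Euclidean distance of the weights, and geodesics are linear. Galois orbits are finite, so by taking the circumcentre \cite[II.2.7]{BH} we see that \emph{the closed convex hull of a Galois orbit contains a filtration defined over $k$}.

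\subsection{Divided powers}

For a form $f=\sum g_ih_i$ without linear term, let $f^{(a)}\in A$ be the coefficient of $t^a$ in $\prod_i\sum_{l<p}(tg_ih_i)^l/l!$. This is the $a$-th divided power of $f$ in the divided power algebra containing $A$. So it is independent of the expression, it is a polynomial function of degree $a$ in $f$, and
\[ (f+g)^{(a)}=\sum_lf^{(l)}g^{(a-l)},\qquad\partial f^{(a)}=f^{(a-1)}\partial f. \]
Put $\Phi_a(f)=\Omega_Ef^{(a)}$.

\begin{lm}\label{lm:witness}
Over $\kb$, let $E$ be sufficiently stable of degree $<\deg f$, and let $s=\str_E(f)<\infty$.
\begin{enumerate}
\item $\Phi_a$ vanishes at $f$ to order at least $a-ps$.
\item If $\Phi_a(f)=0$ for all $a\geq a_0\geq1$, then $s=O(a_0)$.
\end{enumerate}
\end{lm}
\begin{proof}
Since $\Omega_EE=0$, we have $\Omega_Ef^{(l)}=0$ for $l>(p-1)s$. This gives (1).

For (2) let $s>0$. Apply Lemma~\ref{lm:NF2} with a small $\epsilon$, and with $N_0$ so large that $T$ and $E_0$ are $m$-free. Suppose that $a_0\leq\epsilon m$. All degrees below are then $O(\epsilon m)$, and so lie in the free range.

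Write $\Omega_E=\Omega_{E_0}\theta$. By Theorem~\ref{thm:free} and Lemma~\ref{lm:Lfree}, $\theta\neq0$ and $\theta f^{(a)}=0$ in $M(E_0)$ for $a\geq a_0$. Multiply $\theta$ by members of $G$ for as long as it stays nonzero. Then $\theta G=0$ and $\deg\theta\leq pd\epsilon m$, and $\theta\,\phi(x,P)^{(a)}=0$. So the leading form $\bar\theta\neq0$ in $M(T)[\pi]/(\pi^p)$ kills $\phi^{(a)}$ for $a\geq a_0$.

Differentiating with respect to $\pi$ shows that each derivative of $\bar\theta$ of order $l$ kills $\phi^{(a)}$ for $a\geq a_0+l$. One such derivative $\theta_0$ is nonzero and free of $\pi$. Take the first $a$ with $\theta_0\phi^{(a+1)}=0$. Then $\theta_0\phi^{(a)}$ is nonzero and is killed by $\nabla\phi$. Lemma~\ref{lm:ann} gives $m=O(\epsilon m)$, which is false for small $\epsilon$.
\end{proof}

\begin{prop}\label{prop:desc}
Let $E$ be defined over $k$, of degree $<e$, and sufficiently stable over $\kb$.
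\begin{enumerate}
\item If $\str_E\leq s$ on a subspace $U\subseteq R_e$, then $\str_E=O(s)$ on $U\otimes\kb$.
\item Let $\str_E\leq s$ on a subspace $U'\subseteq R_e\otimes\kb$, where $s\geq1$. Suppose that $\dim(U'+\gamma U')\leq\dim U'+h$ for all Galois conjugates. Then $\sum_\gamma\gamma U'$ contains a subspace defined over $k$, of dimension $\geq\dim U'-8h$, on which $\str_E=O(s)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $s\geq1$ in (1) as well. For $a\geq10ps$, the polynomial $\Phi_a$ has multiplicity $\geq0.9a$ at every form of strength $\leq s$. By Lemma~\ref{lm:witness}(2), it suffices to show that these $\Phi_a$ vanish on the space in question.

(1) A nonzero polynomial of degree $a$ has average multiplicity at most $a/|k|$ on the $k$-points \cite{DKSS}.

(2) Let $W=\sum\gamma U'$. Let $w$ be the filtration of $W^*$ with weight $1$ on the annihilator of $U'$ and weight $0$ otherwise. For $w$ and all its conjugates, the components of $\Phi_a|_W$ have weight $\geq0.9a$. This condition is closed and convex. The conjugates are within distance $\sqrt{2h}$ of $w$. So the condition holds for a filtration $v$ that is defined over $k$ and within this distance of $w$. Each monomial of $\Phi_a|_W$ then contains a variable of $v$-weight $>1/2$. There are at most $\dim(W/U')+8h$ such variables. Their common kernel is the required subspace.
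\end{proof}

\subsection{Descent of stability}

At this point of the induction over $k$, we know Theorem~\ref{thm:structure} in degrees $<e$. By \S\S\ref{ss:S1} and~\ref{ss:S4}, we also know (S4) in degree $e$ for systems that are sufficiently stable over $\kb$. The next proposition completes the induction.

\begin{prop}\label{prop:S2}
For each $C$, every sufficiently stable system $E$ of degree $\leq e$ over $k$ is $C$-stable over $\kb$.
\end{prop}
\begin{proof}
Only $E_e$ with $e\geq2$ needs attention. Suppose that a subspace $U'\subseteq E_e\otimes\kb$ of dimension $\rho$ lies in $(E_{<e},G)$ with $|G|<C\rho$. Take $N$ large in terms of $C$, and put $F=E_{<e}^{[N]}$. By Lemma~\ref{lm:planes} and (S2), we may take $F$ to be as regular over $\kb$ as we like. In particular $\Omega_F\neq0$.

A filtration $w$ of $E_e\otimes\kb$ induces one of $E_e^{[N]}\otimes\kb$. Let $\eta(w)$ be the largest weight of a product $\theta$ of members of the latter space with $\Omega_F\theta\neq0$. This function is continuous, convex and Galois invariant. Let $w$ have weight $1$ on $U'$ and $0$ otherwise. As $U'^{[N]}\subseteq(F,G^{[N]})$, we have $\eta(w)\leq p\beta_{e-1}C\rho$. So the same bound holds for a filtration $v$ over $k$ whose weights are nonnegative with sum $\rho$.

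Let $U_1\subset\cdots\subset U_l$ be its steps of weights $v_1>\cdots>v_l>0$, and put $v_{l+1}=0$. Starting from $1$, multiply by members of $U_1^{[N]}$ for as long as the product with $\Omega_F$ stays nonzero, then by members of $U_2^{[N]}$, and so on. Let $\theta_i$ be the product after stage $i$, with $a_i$ factors. Then
\[ \sum_i(v_i-v_{i+1})a_i\leq\eta(v)\leq p\beta_{e-1}C\sum_i(v_i-v_{i+1})\dim U_i. \]
So for some $i$ we have $\deg\theta_i\leq D:=dp\beta_{e-1}C\dim U_i$.

By Theorem~\ref{thm:free}, $F$ has a $4D$-free subsystem $F'$ with $\Omega_F=\Omega_{F'}\theta'$ and $\deg\theta'\leq D$. By Lemma~\ref{lm:Lfree}, $\theta'\theta_i$ is a nonzero element of $M(F')$ that is killed by $U_i^{[N]}$. By Lemma~\ref{lm:ann}, $U_i^{[N]}$ has height $\leq2D$ modulo $F'$, and hence modulo $F$. Now (S4) gives $U_i^{[N]}\subseteq(F,G')$ over $k$, with $|G'|=O(D)$. The ratio $\beta_e/\beta_{e-1}$ tends to infinity with $N$, so we may assume $|G'|\leq\frac14\dim U_i^{[N]}$. Then a subspace of at least three quarters of this dimension lies in $(F,G'_{<e})$. So $E^{[N]}$ is not $1$-stable, contrary to Lemma~\ref{lm:planes}.
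\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Let $E$ be the system. By (S2), the system $\mathrm TE$ from \S\ref{sec:geo} is $C$-regular over $\kb$ with $C$ large. So $\Omega_{\mathrm TE}\neq0$ by Theorem~\ref{thm:free} and Lemma~\ref{lm:Lfree}. Hence some coefficient $g(x)$ of $\prod_i(\partial_vf_i)^{p-1}$ modulo $(v_1^p,\ldots,v_n^p)$ satisfies $g\,\Omega_E\notin(x_1^p,\ldots,x_n^p)$.

Let $q=|k|$. By flatness of Frobenius, applied repeatedly,
\[ g\prod_if_i^{q-1}=(g\,\Omega_E)\,\Omega_E^p\cdots\Omega_E^{q/p}\notin(x_1^q,\ldots,x_n^q). \]
For $y\in k^t$, this is up to sign the leading form of $g\prod_i(1-(f_i-y_i)^{q-1})$. So that polynomial is a nonzero function on $k^n$. At a point $x$ where it does not vanish, $f_i(x)=y_i$ for all $i$ and $g(x)\neq0$. The latter forces the linear forms $\partial_vf_i(x)$ to be independent.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

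For a form $f$ of degree $d$ over $\bar K$, let $b(f)$ be the codimension of $\{df=0\}$. We use the inequalities
\begin{equation}\label{eq:schmidt}
b(f)/2\leq\str(f)\leq(d-1)\,b(f).
\end{equation}
The second is the form of Schmidt's theorem proved in \cite{KLP}. It holds when the characteristic does not divide $d$.

\subsection{Proof of Main Theorem II}

Let $U$ be the span of the $f_i$. If $K$ is finite, then $U$ is $C$-stable and Theorem~\ref{thm:points} applies. So let $K$ be local, with ring of integers $O$, uniformiser $\varpi$ and residue field $k$. It suffices to find a nonsingular zero: the image then contains a neighbourhood of $0$, and by homogeneity it is all of $K^r$. Let $C_0$ be an integer such that Theorem~\ref{thm:points} holds for $C_0$-stable systems. Put $U_0=U\cap O[x]$.

A \emph{model} consists of a graded polynomial ring $O[y]$ with variables of degree $<d$, a graded homomorphism $O[x]\to O[y]$, and a graded free $O$-module $\cE$ of finite rank in degrees $1,\ldots,d$ with a graded map to $O[y]$. We require the following.
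\begin{enumerate}
\item For $j<d$, taking linear terms embeds $\cE_j$ in the span of the variables of degree $j$, with cokernel of finite length $\ell_j$. For $j=1$, use $\cE_1\oplus O[x]_1$ in place of $\cE_1$.
\item Under the resulting isomorphism $K[y]/(\cE_{<d})\cong K[x]$, the module $\cE_d$ maps isomorphically to a lattice in $U$ containing $U_0$. Let $-\ell_d$ be the length of the quotient by $U_0$.
\end{enumerate}
One model is given by $y=x$ and $\cE=U_0$. Put $\Psi=\sum_{j\leq d}C_0^j\ell_j$.

\begin{lm}
If $C$ is large, then $\Psi$ is bounded below on the set of models.
\end{lm}
\begin{proof}
Put $C'=2dC_0^d$. We claim that there is an $L$ with the following property: if $\rho$ members of a basis of $U_0$ lie in $\varpi^LO[x]+(G)$, where $G\subseteq K[x]$ consists of forms of degree $<d$, then $|G|\geq C'\rho$. Otherwise, by compactness, some $\rho$-dimensional subspace of $U$ would consist over $\bar K$ of limits of forms with $b\leq2C'\rho$. This condition is closed, so by \eqref{eq:schmidt} the hypothesis would fail for $C=2dC'$.

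Take a model, and put the maps in (1) in Smith normal form, with exponents $a_i$. In $K[x]$, the element $\varpi^{a_i}y_i$ then lies in $O[x]$ if $\deg y_i=1$. Otherwise it is an integral polynomial in the $y$'s of smaller degree. For an integer $t\geq0$ put $G_t=\{y_i\mid a_i>t\}$. By induction on the degree, each variable of degree $j$ lies in $\varpi^{-(2j-1)t}O[x]+(G_t)$. Hence $\cE_d\subseteq\varpi^{-2dt}O[x]+(G_t)$.

Choose a basis $u_1,\ldots,u_r$ of $U_0$ such that the $\varpi^{-m_i}u_i$ form a basis of $\cE_d$. By the claim, $|G_t|\geq C'\,\#\{i\mid m_i\geq2dt+L\}$. Summing over $t$ gives
\[ \sum_{j<d}\ell_j=\sum_ia_i\geq C_0^d\sum_i(m_i-L). \]
So $\Psi\geq-C_0^drL$.
\end{proof}

Take a model with $\Psi$ minimal. We claim that $\cE/\varpi$ is a $C_0$-stable system in $k[y]$. If not, there are members $u_1,\ldots,u_\rho$ of a basis of some $\cE_j$, and fewer than $C_0\rho$ forms $g_i\in O[y]$ of degree $<j$, such that
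\[ u_a\equiv\sum_ig_ih_{ai}+\varpi w_a\pmod{(\cE_{<j})}. \]
Adjoin variables $y_i'$ and relations $\varpi y'_i-g_i$, and replace $u_a$ by $u_a'=\sum_iy_i'h_{ai}+w_a$. Then $\varpi u_a'\equiv u_a$ modulo the relations of degree $<j$, and the linear term of $u_a$ has been divided by $\varpi$. So we have a new model. In it, $\ell_j$ has dropped by $\rho$, and each $g_i$ has raised $\ell_{\deg g_i}$ by one. This lowers $\Psi$, a contradiction.

By Theorem~\ref{thm:points} and Hensel's lemma, $\cE$ has a zero over $O$ with Jacobian of full rank. By (1) and (2), this is a nonsingular zero of $U$ over $K$. \qed

\subsection{Proof of Main Theorem I}

Put $W=(K^m)^*$. Since $d!$ is invertible, $S^j(V\otimes W)=\bigoplus_{\mu\vdash j}S_\mu(V)\otimes S_\mu(W)$ for $j\leq d$. The coordinates of the map $\phi\mapsto S_\lambda(\phi)f$ span the space of forms $f\otimes\ell$ with $\ell\in S_\lambda(W)$. We check the hypothesis of Main Theorem II, working over $\bar K$. Let $s$ be the strength of $f$.

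First, $b(f\otimes\ell)\geq cs$ for all $\ell\neq0$, where $c>0$ depends only on $d$. To see this, choose a linear map from $W$ to a $d$-dimensional space $W_0$ under which $\ell$ has nonzero image $\ell_0$. Each $S^j(V\otimes W_0)$ is a sum of boundedly many spaces $S_\mu(V)$. Some equivariant linear map $S^d(V\otimes W_0)\to S_\lambda(V)$ sends $f\otimes\ell_0$ to $f$, and it sends each product of two forms to a tensor of bounded strength. So $s=O(\str(f\otimes\ell))$, and \eqref{eq:schmidt} applies.

Now let $U'\subseteq S_\lambda(W)$ have dimension $\rho$, and suppose $b(f\otimes\ell)\leq h$ on $U'$. This condition is closed and $\GL(W)$-invariant. After a degeneration by the diagonal torus, $U'$ therefore has a basis of weight vectors. Each of them involves at most $d$ coordinates of $W$, and each coordinate is involved in at most $dm^{d-1}$ of them. So we can pick at least $\rho/(d^2m^{d-1})$ basis vectors with disjoint supports. The corresponding forms are in disjoint sets of variables, so $b$ is additive on their sum. Hence
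\[ h\geq\frac{cs}{d^2m^{d-1}}\,\rho. \]
By \eqref{eq:schmidt}, the hypothesis of Main Theorem II holds once $s/m^{d-1}$ is large. \qed

\section{Further examples}\label{sec:ex}

\subsection{Sharpness and special cases}

\begin{ex}\label{ex:optimal}
Let $K$ be local. Tensors in $S_\lambda(\bar K^n)$ of strength $\leq s$ depend on $O(sn^{d-1})$ parameters. So for large $n$, a general element of $S_\lambda(K^n)$ has strength at least $cn$. If it is $m$-universal, then $mn\geq\dim S_\lambda(K^m)$, which has order $m^d$. So for large $m$ there are tensors of strength at least $c'm^{d-1}$ that are not $m$-universal. Over a finite field, counting substitutions gives the same conclusion for $x_1^d+\cdots+x_n^d$.
\end{ex}

\begin{ex}\label{ex:additive}
Let $p$ be odd, and let $v_1,\ldots,v_n$ be the union of at least $2C(p-1,p)$ bases of $\FF_p^r$. Consider the map $x\mapsto\sum_ix_i^{p-1}v_i$. A $\rho$-dimensional space of its coordinate forms involves at least $\rho$ variables from each basis. The strength of a diagonal form is at least half its number of terms. So Main Theorem II applies, and every vector in $\FF_p^r$ is the sum of a subfamily of the $v_i$.
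\end{ex}

\subsection{The role of the characteristic}

\begin{ex}
The form $\sum_{i=1}^n(x_i^py_i-x_iy_i^p)$ has degree $p+1$ and strength at least $n$, but it vanishes on all of $\FF_p^{2n}$. So over finite fields, both main theorems need a condition on the characteristic.
\end{ex}

The arguments above do not cover local fields with $p\leq d$. They also leave open whether the constants can be taken independent of $p$ for $p>d$.

\end{document}
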